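\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Nearly tight bounds for preemptive total flow time\\ on unrelated machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The approximability of preemptive flow time is well understood on a single machine, even with
weights. On many machines, basic questions are open already without weights. We study total flow
time on unrelated machines in the classical preemptive model, in which an interrupted job may
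resume on any machine. Let $n$ be the number of jobs and let $P$ be the ratio between the largest
and the smallest finite processing time. The best known approximation ratio was
$O(\sqrt{\log n}\log P)$, and the best known lower bound was APX-hardness.

We give a randomized polynomial time $O(\log\min\{n,P\})$-approximation algorithm, and we show that
its dependence on $P$ is essentially optimal: under the Small-Set Expansion Hypothesis and
$\mathrm{NP}\not\subseteq\mathrm{BPP}$, there is no $(\log P)^{1-\epsilon}$-approximation for any
$\epsilon>0$. We also prove that a ratio of $o(\sqrt{\log n/\log\log n})$ is NP-hard to achieve, even
if each job has the same processing time on all machines that can process it.

Earlier algorithms round a linear program to an integral assignment and lose the discrepancy of
this rounding in addition to $\log P$. We round it only to a sparse assignment, for which we obtain
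constant discrepancy. Each job migrates only with a small constant probability of our choice.
\end{abstract}

\section{Introduction}

The flow time of a job measures how long it stays in the system, and minimizing the sum of these
times is one of the central problems in scheduling. We are given $m$ machines and $n$ jobs. Job $j$
has a release time $r_j\ge 0$ and a processing time $p_{ij}\in(0,\infty]$ on each machine $i$, at least
one of which is finite. All finite values are rational. Running $j$ on $i$ for time $t$ completes a
fraction $t/p_{ij}$ of it. At any moment a machine runs at most one job and a job runs on at most one
machine. Jobs can be preempted, and they can \emph{migrate}, i.e., resume on another machine. If $j$
completes at time $C_j$ then its flow time is $F_j=C_j-r_j$, and we want to minimize $\sum_jF_j$. In
three-field notation this is $R\mid r_j,\mathrm{pmtn}\mid\sum F_j$. We write $P$ for the ratio between the
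largest and the smallest finite $p_{ij}$. The special case $p_{ij}\in\{p_j,\infty\}$ is called
\emph{restricted assignment}.

Schuurman and Woeginger~\cite{SW99} asked for constant factor approximations for two preemptive flow
time problems: the weighted one on a single machine, and the unweighted one on identical machines. The
first question was answered by Batra, Garg, and Kumar~\cite{BGK18} together with Feige, Kulkarni, and
Li~\cite{FKL19}. Rohwedder and Wiese~\cite{RW21} brought the ratio down to $2+\epsilon$, and Armbruster,
Rohwedder, and Wiese~\cite{ARW23} found a PTAS. It is natural to ask how much of this survives on many
machines.

On identical machines, Leonardi and Raz~\cite{LR07} proved a ratio of $O(\log\min\{n/m,P\})$. For unrelated
machines, Bansal and Kulkarni~\cite{BK15} gave an $O(\log n\log P)$-approximation. Bansal, Rohwedder, and
Svensson~\cite{BRS22} showed that the factor $\log n$ can be replaced by any bound for the prefix
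Beck--Fiala problem in discrepancy theory. This yields $O(\sqrt{\log n}\log P)$, which can be attained
efficiently with the vector balancing algorithm of Aden-Ali~\cite{Ade26}. These algorithms never
migrate a job, but they are analyzed against a linear program (LP) that is also a relaxation when migration
is allowed. In either model it was open whether $O(\log P)$ is achievable.

With migration, the gap to the lower bounds has been much larger. The known $\Omega(\log P/\log\log P)$
hardness~\cite{GK07,GKM08} is for schedules without migration. In that model it is hard to
decide whether a batch of jobs can be finished by a deadline, whereas with migration this is a linear
program~\cite{LL78}. To our knowledge, the strongest lower bound for our problem was the APX-hardness due to
Sitters~\cite{Sit17}, so even a constant ratio had not been excluded.

\subsection{Our contribution}

We determine the approximability of the problem in terms of $P$ up to a factor $(\log P)^{\epsilon}$,
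assuming the Small-Set Expansion Hypothesis. Our first result extends the logarithmic guarantee
for identical machines to unrelated machines.

\begin{thm}\label{thm:alg}
There is a randomized polynomial time algorithm that, given $\phi\in(0,1/2]$, computes a schedule of expected
total flow time $O(\log(1/\phi)\cdot\log(2\min\{n,P\}))\cdot\OPT$. Each job is processed on a single machine
with probability at least $1-\phi$.
\end{thm}

For constant $\phi$ the ratio is $O(\log\min\{n,P\})$. In particular, it is constant if $P$ is constant.
The idea is that the LP solution need not be made integral. It suffices that each machine
remains in use by a job with probability proportional to the corresponding LP value. We achieve this with only
constant discrepancy, using random walks that are confined to a box. Then we limit the rate of each piece
of a job to the fraction of the job that it represents. With these limits the machines can be scheduled
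independently of each other.

Our second result shows that the exponent of $\log P$ cannot be improved.

\begin{thm}\label{thm:sse}
Assume the Small-Set Expansion Hypothesis and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. For each $\epsilon>0$ and each
sufficiently large $P_0$ there is no randomized polynomial time $(\log P_0)^{1-\epsilon}$-approximation
algorithm for the instances with $P\le P_0$.
\end{thm}

The reduction uses a feature that is specific to migration. A job without any slack can move to a slower
machine only if it also gets some time on a faster one. Hence, such a job acts as an AND gate for spare
capacity. We combine these gates into a network of constant depth. If the input graph has a small
non-expanding set, then postponing very few jobs creates spare capacity throughout the last layer of the
network. Otherwise, this requires postponing far more jobs.

Our third result needs only $\mathrm{P}\ne\mathrm{NP}$. It shows that the constant ratio that Schuurman and
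Woeginger asked for is impossible once each job is limited to a subset of the identical machines.

\begin{thm}\label{thm:np}
There is a constant $c>0$ such that it is NP-hard to approximate total flow time with migration within a
factor $c\sqrt{\log n/\log\log n}$, even for restricted assignment.
\end{thm}

Our results leave three questions open. They do not decide whether a constant ratio is possible on identical
machines. They do not give $O(\log P)$ when migration is forbidden entirely; the choice $\phi=1/(4n)$ only
recovers the bound of~\cite{BK15}. Finally, as a function of $n$ alone our upper and lower bounds are still
about a square apart.

\subsection{Other related work}

Without migration, $O(\log P)$-approximations are known for identical machines~\cite{AALR99}, related
machines~\cite{GK06}, and restricted assignment~\cite{GK07}. The benefit of migration for scheduling with
deadlines was studied recently in~\cite{KK26,MZ26}.

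We build on several known techniques. Rounding a fractional solution one bit at a time goes back to
Lov\'asz, Spencer, and Vesztergombi~\cite{LSV86}, and we pair up parts of a job as in~\cite{BRS22}.
Smirnov and Vershynin~\cite{SV26} keep a random walk inside a convex body by discarding steps according to the
Metropolis rule, and Altschuler and Tikhomirov~\cite{AT26} use such walks for online vector balancing. We use
this walk with the uniform distribution on a box. Phases of shrinking length followed by a stream of tiny jobs
appear in the lower bounds of~\cite{LR07,GK07}. Our use of randomly permuted tuples of vertices follows
Raghavendra, Steurer, and Tulsiani~\cite{RS10,RST12}. The proof of Theorem~\ref{thm:np} uses list decoding as
in the hardness of set cover~\cite{LY94}, and expanders for degree reduction in the spirit of~\cite{PY91}.

\section{Reduction to a sparse assignment}\label{sec:alg}

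At the loss of a constant factor we can assume that $P\le n^5$, that the smallest processing time is $1$, and
that all release times are integers. This does not increase $P$ (see Appendix~\ref{app:simplify}). We number
the jobs such that $r_1\le\dots\le r_n$. If $2^{k-1}<p_{ij}\le2^k$ then we say that $j$ has \emph{class} $k$ on
machine $i$. There are $O(\log(2P))$ classes.

Here and in the later sections we describe schedules by rates. Suppose that during some interval each job $j$
is to run on each machine $i$ at a constant rate, and that these rates sum to at most $1$ for each job and
for each machine. By the Birkhoff--von Neumann theorem, the matrix of rates is a convex combination of
polynomially many matchings, which can be computed efficiently. Running these matchings one after the other
gives a feasible schedule that does the same work by the end of the interval (see~\cite{LL78}).

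We use the standard time-indexed relaxation, in which $y_{ijt}$ is the time that $j$ spends on $i$ during
$[t,t+1)$. As $\OPT\le n^2P$, we need this variable only if $p_{ij}<\infty$ and $r_j\le t<r_j+n^2P$.
\begin{align*}
\min\ \sum_{i,j,t}\Big(\frac{t-r_j}{p_{ij}}&+1\Big)y_{ijt}\\
\sum_{i,t}y_{ijt}/p_{ij}&=1&&\forall j\\
\sum_jy_{ijt}&\le1&&\forall i,t\\
y_{ijt}&\ge0&&\forall i,j,t
\end{align*}
Any schedule yields a solution in which job $j$ contributes at most $2F_j$. Thus the optimal value satisfies
$\LP\le2\,\OPT$. We fix an optimal solution $y$ and put $x_{ij}:=\sum_ty_{ijt}/p_{ij}$. Note that
$\sum_{i,j}x_{ij}p_{ij}\le\LP$. We will prove the following lemma in Section~\ref{sec:round}.

\begin{lem}\label{lem:sparse}
There is a value $C=O(\log(1/\phi))$ such that in polynomial time we can sample $x'\ge0$ with
$\sum_ix'_{ij}=1$ for each job $j$ and with the following properties:
\begin{enumerate}
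\item for each machine $i$, each class $k$, and each set $I$ of consecutive jobs, it always holds that
\[\Big|\sum_{j\in I\text{ of class $k$ on $i$}}(x'_{ij}-x_{ij})\,p_{ij}\Big|\le C\cdot2^k,\]
\item $\Pr[x'_{ij}>0]\le4x_{ij}$ for all $i$ and $j$,
\item for each job $j$, with probability at least $1-\phi$ there is a machine $i$ with $x'_{ij}=1$.
\end{enumerate}
\end{lem}

\paragraph{The schedule.}
If $x'_{ij}>0$ then job $j$ has a \emph{piece} on machine $i$, with volume $x'_{ij}p_{ij}$ and \emph{rate
limit} $x'_{ij}$. Each machine orders the jobs by increasing class, and by increasing index within a class. At
any time it goes through its released and unfinished pieces in this order. It gives each of them the minimum
of its rate limit and the capacity that is still unused. The rate limits of a job sum to $1$, so the rates are
feasible. They change only when a piece is released or completed. Hence, we obtain in polynomial time a
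schedule in which each job is complete when its last piece is.

\paragraph{Bounding the cost.}
We first bound the lifetime of a piece by a quantity that does not depend on $x'$. Let $j$ have class $k$ on
machine $i$. Let $H_{ij}$ consist of $j$ and all jobs that precede it in the order of $i$. With $C':=2C+2$ we
define
\begin{align*}
V_{ij}(s,t)&:=\sum_{j'\in H_{ij}:\ s\le r_{j'}\le t}x_{ij'}p_{ij'},\\
T_{ij}&:=\{t\ge r_j:\ t-s\le V_{ij}(s,t)+C'2^k\text{ for some }s\le r_j\}.
\end{align*}
We write $|T_{ij}|$ for the Lebesgue measure of $T_{ij}$.

\begin{lem}\label{lem:lifetime}
If $j$ has a piece on $i$, then this piece is complete by time $r_j+|T_{ij}|$.
\end{lem}
\begin{proof}
Suppose that the piece is unfinished at a time $t\ge r_j$. It suffices to show that $t\in T_{ij}$. Call a time
\emph{saturated} if the pieces of $H_{ij}$ on $i$ receive total rate $1$. At any other time, all of these pieces
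that are released and unfinished run at their rate limits. Our piece needs time $p_{ij}$ at its rate limit.
Therefore, at most $2^k$ units of time in $[r_j,t)$ are not saturated.

Let $s\le r_j$ be minimal such that all of $[s,r_j)$ is saturated. Just before $s$, the rate limits of the
pending pieces of $H_{ij}$ sum to less than $1$. Thus their total volume is at most $2^k$. By the first property
in Lemma~\ref{lem:sparse}, summed over the classes up to $k$, the pieces of $H_{ij}$ that are released in $[s,t]$
have total volume at most $V_{ij}(s,t)+2C\cdot2^k$. Comparing the saturated time in $[s,t)$ with the available
volume gives $t-s-2^k\le2^k+V_{ij}(s,t)+2C\cdot2^k$.
\end{proof}

\begin{lem}\label{lem:sum}
It holds that $\sum_{i,j}x_{ij}|T_{ij}|\le O(C\log(2P))\cdot\LP$.
\end{lem}
\begin{proof}
We view $y$ as running $j$ on $i$ at rate $y_{ijt}$ throughout $[t,t+1)$. Let $u_i(t)\le1$ be the total rate on
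machine $i$ at time $t$. Let $B_{ik}(t)$ be the volume that $y$ processes on $i$ after time $t$ for jobs of class
at most $k$ that are released by time $t$. Since $\sum_{k:2^k\ge p}2^{-k}\le2/p$ and $p_{ij}\ge1$, we have
\begin{equation}\label{eq:backlog}
\sum_{i,k}2^{-k}\int B_{ik}(t)\,dt\le\sum_{i,j,t}\frac{2}{p_{ij}}(t+1-r_j)\,y_{ijt}\le2\,\LP.
\end{equation}

Fix $i$ and $k$. Consider a job $j$ of class $k$, a time $t\in T_{ij}$, and a time $s$ that witnesses this. Let
$L_j(t)$ be the sum of $x_{ij'}p_{ij'}$ over the jobs $j'>j$ of class $k$ with $r_{j'}\le t$. The volumes
$V_{ij}(s,t)$ and $L_j(t)$ belong to disjoint sets of jobs of class at most $k$ that are released in $[s,t]$.
Hence $V_{ij}(s,t)+L_j(t)\le\int_s^tu_i+B_{ik}(t)$. By the choice of $s$ this implies
\begin{equation}\label{eq:key}
L_j(t)+\int_{r_j}^t(1-u_i)\le B_{ik}(t)+C'2^k.
\end{equation}
Let $N(t)$ be the sum of $x_{ij}$ over the jobs $j$ of class $k$ with $t\in T_{ij}$. Applying~\eqref{eq:key} to
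the first of these jobs shows that $N(t)\le1+2C'+2B_{ik}(t)/2^k$.

Let $Q$ be the set of times with $B_{ik}(t)<2^k$. Outside of $Q$ we have $N(t)\le(2C'+3)B_{ik}(t)/2^k$. On $Q$ we
have $N(t)\le(2C'+3)u_i(t)+(1-u_i(t))N(t)$. Moreover, applying~\eqref{eq:key} to the times in $T_{ij}\cap Q$ shows
that $\int_{T_{ij}\cap Q}(1-u_i)\le(C'+1)2^k\le2(C'+1)p_{ij}$. Altogether,
\[
\sum_{j\text{ of class }k}x_{ij}|T_{ij}|=\int N
\le(2C'+3)\Big(2^{-k}\int B_{ik}+\int u_i+\sum_{j\text{ of class }k}x_{ij}p_{ij}\Big).
\]
We sum this over $i$ and $k$. The first terms contribute at most $2\,\LP$ by~\eqref{eq:backlog}, the second terms
at most $\LP$ per class, and the third terms at most $\LP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemma~\ref{lem:lifetime} we have $F_j\le\sum_{i:x'_{ij}>0}|T_{ij}|$. The sets $T_{ij}$ do not depend on $x'$.
Thus the second property in Lemma~\ref{lem:sparse} gives $\E[\sum_jF_j]\le4\sum_{i,j}x_{ij}|T_{ij}|$, and
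Lemma~\ref{lem:sum} yields the bound on the cost. The third property yields the claim on migration.
\end{proof}

\section{Computing a sparse assignment}\label{sec:round}

In this section we prove Lemma~\ref{lem:sparse}. Let $H$ be the smallest power of two with $H\ge2nm^2$. For each
job $j$ we round all values $x_{ij}$ except for a largest one down to multiples of $1/H$, and we add the
difference to this largest one. Each value changes by at most $m/H\le1/(nm)$. Since the largest value is at least
$1/m$, no value more than doubles. Now we represent $j$ by $H$ \emph{tokens} of weight $1/H$. Each token is
located on a machine, and at most $2Hx_{ij}$ of them are on machine $i$.

\paragraph{Stages.}
There is one stage for each $u=1/H,2/H,4/H,\dots,1/2$. Jobs may become \emph{frozen}, after which we do not touch
them. At the start of stage $u$ each other job has $1/u$ tokens of weight $u$, and we partition them into pairs.
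To \emph{decide} a pair means to double the weight of one token, the \emph{winner}, and to delete the other. We
try to decide the pairs in $\pi:=6+\lceil\log_2(1/\phi)\rceil$ passes. A job that still has an undecided pair
afterwards becomes frozen. In the end, $x'_{ij}$ is the total weight of the tokens of $j$ on $i$.

\paragraph{Passes.}
We work with vectors that have one coordinate for each combination of a machine and a class. Consider a pair of
job $j$ whose tokens are on machines $i$ and $i'$, where $j$ has classes $k$ and $k'$. Its vector is
\[v:=u\cdot\big(2^{-k}p_{ij}\,e_{(i,k)}-2^{-k'}p_{i'j}\,e_{(i',k')}\big),\qquad\|v\|_1\le2u.\]
Fix a grid that contains all of these vectors and a number $w_u\in[4\sqrt u,8\sqrt u]$ that is a multiple of the
grid width. Polynomially many bits suffice for this. Let the \emph{box} consist of the grid points with all
coordinates in $[0,w_u)$.

A pass starts with a new uniformly random point $Z$ in the box. It handles the undecided pairs in the order of
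their jobs. For a pair with vector $v$ it draws a uniformly random sign $\sigma$. If $Z+\sigma v$ lies in the
box, then we replace $Z$ by $Z+\sigma v$ and decide the pair. The first token wins if $\sigma=1$ and the second
one wins if $\sigma=-1$. If $Z+\sigma v$ lies outside of the box, then nothing changes.

\begin{lem}\label{lem:stage}
Condition on any outcome of the stages before stage $u$. Then each token wins in stage $u$ with probability at
most $1/2$, and each job becomes frozen in stage $u$ with probability at most $\phi u^2$.
\end{lem}
\begin{proof}
Consider a pass and condition on everything before it. This fixes its list of pairs. The transition matrix of
each step is symmetric, so $Z$ is uniformly distributed on the box before each step. The map $z\mapsto z+v$
shows that the steps $+v$ and $-v$ are allowed from equally many points. Hence the two tokens of a pair are
equally likely to win in this pass, which proves the first claim.

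A step leaves the box with probability at most $\|v\|_1/w_u\le\sqrt u/2$. Therefore, a pair remains undecided in
all passes with probability at most $(\sqrt u/2)^{\pi}\le\phi u^3$. A job has fewer than $1/u$ pairs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Consider the sum in the first property, divided by $2^k$. The initial rounding changes it by at most $1$. The
change during a pass equals the difference between two values of $Z$ in the coordinate $(i,k)$, and thus it is
at most $w_u$ in absolute value. Hence, we can take $C=1+\pi\sum_uw_u\le1+20\pi$.

By Lemma~\ref{lem:stage}, a given token wins in all stages before stage $u$ with probability at most $1/(Hu)$. If
it exists in the end, then either it wins in all stages, or for some $u$ it wins in all stages before $u$ and its
job becomes frozen in stage $u$. This has probability at most
\[\frac1H+\sum_u\frac{\phi u^2}{Hu}\le\frac2H.\]
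A union bound over the tokens of $j$ on $i$ gives the second property. Finally, a job ever becomes frozen with
probability at most $\sum_u\phi u^2\le\phi$, and otherwise it ends with a single token.
\end{proof}

\section{From a single deadline to flow time}\label{sec:phases}

Both of our lower bounds start from a gap in the number of jobs that miss a common deadline. In this section we
turn such a gap into a gap for total flow time.

\begin{defn}
Let $1/\theta\ge2$ be an integer. An \emph{$(M,\theta)$-gadget} is an instance with $M$ machines in which all jobs
are released at time $0$, all finite processing times lie in $[\theta,2]$, and each machine can process at most
$1/\theta$ of the jobs. In a schedule for it, a job $j$ is \emph{late} if at time $1$ its unfinished fraction is
at least $\theta/\min_ip_{ij}$.
\end{defn}

Thus a late job needs at least $\theta$ further units of time, no matter where it runs.

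\begin{lem}\label{lem:phases}
Given an $(M,\theta)$-gadget and an integer $R\ge1$, we can construct an instance with $M\cdot(1/\theta)^{O(R)}$ jobs
and $P\le(1/\theta)^{O(R)}$, in time polynomial in its size, such that
\begin{enumerate}
\item if all but $M/R$ jobs of the gadget can be completed by time $1$, then $\OPT\le9M/\theta$,
\item if each schedule for the gadget has at least $\alpha M$ late jobs, then $\OPT\ge\alpha RM/\theta$.
\end{enumerate}
If the gadget is a restricted assignment instance, then so is the new instance.
\end{lem}
\begin{proof}
Let $\beta:=\theta/4$, $t_0:=0$, and $t_{\ell+1}:=t_\ell+\beta^\ell$. We keep the $M$ machines. For
$\ell=0,\dots,R-1$ we release at time $t_\ell$ a copy of the jobs of the gadget, with all processing times
multiplied by $\beta^\ell$. We call $[t_\ell,t_{\ell+1})$ the \emph{phase} of this copy. The phases are followed by a
\emph{stream} during $[t_R,t_R+1/\theta)$. With $\sigma:=\beta^R$, at each of the times $t_R,t_R+\sigma,\dots$ in this
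interval we release one job per machine, which has processing time $\sigma$ and can run only there.

In the first case we use the given schedule in each phase, and we run each job of the stream upon its release.
A copy has at most $M/\theta$ jobs and $\sum_\ell\beta^\ell\le4/3$. So the jobs completed in this way have total
flow time at most $3M/\theta$. At most $M$ jobs remain. After the stream we run each of them on some machine that
can process it. This takes time at most $3/\theta$ per machine. Hence each of them has flow time at most $6/\theta$.

In the second case consider any schedule. For each $\ell$, at least $\alpha M$ jobs of copy $\ell$ need time at
least $\theta\beta^\ell$ after $t_{\ell+1}$. We have $t_R-t_{\ell+1}\le\theta\beta^\ell/3$, and a job runs on only one
machine at a time. Thus each of these $\alpha RM$ jobs needs time at least $\sigma$ after $t_R$. Let
$0\le s<1/\theta$. By time $t_R+s$ the stream has released at least $Ms/\sigma$ jobs. Of these jobs and the
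$\alpha RM$ jobs above, at most $Ms/\sigma$ in total can be complete. So at least $\alpha RM$ jobs are waiting or
running throughout the stream.
\end{proof}

\section{Hardness for unrelated machines}\label{sec:sse}

In this section we prove Theorem~\ref{thm:sse}. In view of Lemma~\ref{lem:phases}, we want gadgets in which both
$1/\alpha$ and $\log(1/\theta)$ are small powers of $R$. We obtain them from the following problem.

\begin{defn}
A \emph{$(d,K)$-network} consists of nodes in layers $0,\dots,d$. Each node $v$ in a layer $\ell\ge1$ has two sets
$A(v)$ and $B(v)$, each of at most $K$ nodes of layer $\ell-1$. Each node belongs to $A(v)\cup B(v)$ for at most
$K$ nodes $v$. Given a set $X$ of nodes, a node $v$ is \emph{active} if $v\in X$, or if $v$ is not in layer $0$ and
both $A(v)$ and $B(v)$ contain an active node. We call $X$ a \emph{seed} if all nodes of layer $d$ are active.
\end{defn}

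For a regular graph $G=(V,E)$ let $\mu$ be the uniform measure on $V$. The \emph{expansion} of $S\subseteq V$ is the
probability that a random neighbor of a random vertex of $S$ lies outside of $S$.

\begin{hyp}[Small-Set Expansion Hypothesis~\cite{RS10}]\label{hyp:sse}
For each $\eta>0$ there is a $\delta>0$ such that it is NP-hard to distinguish the following cases for a regular
graph $G$. \textsc{Yes}: some set of measure $\delta$ has expansion at most $\eta$. \textsc{No}: each set of measure
$\delta$ has expansion at least $1-\eta$.
\end{hyp}

We will prove the next two lemmas in Sections~\ref{sec:gadget} and~\ref{sec:network}.

\begin{lem}\label{lem:gadget}
Let $d,K\ge2$ be constants. From a $(d,K)$-network with $M$ nodes we can construct in polynomial time a
$(2M,\theta)$-gadget with $\log(1/\theta)=O_d(\log K)$ such that the following holds, where $s$ is the minimum size of
a seed. All but $s$ jobs can be completed by time $1$, and each schedule has at least $s/2$ late jobs.
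\end{lem}

\begin{lem}\label{lem:network}
For each $d\ge9$ and each sufficiently large integer $f$ there is an $\eta>0$ with the following property. For the
corresponding $\delta$ in Hypothesis~\ref{hyp:sse}, a randomized polynomial time algorithm maps $G$ to a
$(d,f^{d+5})$-network with $M$ nodes such that with probability at least $0.9$
\begin{enumerate}
\item in the \textsc{Yes} case there is a seed of size at most $M/f^{d-1}$,
\item in the \textsc{No} case each seed has size more than $M/f^7$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:sse}]
We may assume $\epsilon<1$. Let $d:=\lceil10/\epsilon\rceil$ and $f:=\lfloor(\log P_0)^{1/d}\rfloor$. We apply
Lemmas~\ref{lem:network} and~\ref{lem:gadget}, and then Lemma~\ref{lem:phases} with $R=f^{d-1}$ and
$\alpha=1/(4f^7)$. For large $P_0$ the resulting instance has $\log P=O_d(f^{d-1}\log f)\le f^d\le\log P_0$. Its optimal
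values in the two cases differ by a factor of at least $\alpha R/9=f^{d-8}/36$, which exceeds
$10(\log P_0)^{1-\epsilon}$ for large $P_0$. By Markov's inequality, an algorithm with expected ratio
$(\log P_0)^{1-\epsilon}$ would distinguish the two cases with bounded error.
\end{proof}

\subsection{Gadget for a network}\label{sec:gadget}

We now prove Lemma~\ref{lem:gadget}. For the layers $\ell=0,\dots,d$ we define
\[
a_\ell:=(2K)^{-\ell-1},\qquad\epsilon_d:=(2K)^{-d-3},\qquad\epsilon_{\ell-1}:=\epsilon_\ell^3,\qquad
\zeta_\ell:=\frac{\epsilon_{\ell-1}}{Ka_\ell},\qquad\theta:=\epsilon_0^3,
\]
where the third and the fourth definition are for $\ell\ge1$. We will use that $4\epsilon_\ell\le a_\ell$, that
$10K^2\epsilon_\ell\le1$, and that $\epsilon_{\ell-1}/K\le\zeta_\ell\le1/2$. Each node $v$, say in layer $\ell$, has a
\emph{main machine} and a \emph{side machine}. It owns the following jobs, for which all unspecified processing
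times are infinite.
\begin{itemize}
\item The \emph{main job} has processing time $1$ on the main machine of $v$. If $\ell\ge1$, it also has processing
time $1/(1-\zeta_\ell)$ on the main machines of $A(v)$, and $1/2$ on the side machines of $B(v)$.
\item There are $1/\epsilon_\ell$ \emph{small jobs} with processing time $\epsilon_\ell$ on the side machine of $v$.
One of them is \emph{movable}: it has the same processing time on the main machine of $v$.
\item If $\ell=d$, there is a \emph{demand job} with processing time $\epsilon_d$ on the main machine of $v$.
\end{itemize}
This is a $(2M,\theta)$-gadget, since each machine can process at most $1/\epsilon_0+K+3\le1/\theta$ jobs.

\paragraph{From a seed to a schedule.}
Let $X$ be a seed. We define constant rates on $[0,1]$. The jobs of an inactive node fill its own two machines.
An active node runs its movable job, and its demand job if it has one, on its main machine. It runs its other
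small jobs on its side machine. The main jobs of the nodes in $X$ are not processed.

For an active node $v\notin X$ in layer $\ell$ we choose active nodes $u\in A(v)$ and $u'\in B(v)$. We run the main
job of $v$ at rate $a_\ell$ on the main machine of $u$, at rate $\zeta_\ell a_\ell=\epsilon_{\ell-1}/K$ on the side
machine of $u'$, and at rate $1-a_\ell-\zeta_\ell a_\ell$ on its own main machine. The completed fraction is
\[(1-\zeta_\ell)a_\ell+2\zeta_\ell a_\ell+(1-a_\ell-\zeta_\ell a_\ell)=1.\]
Consider an active node in layer $\ell$. The next layer uses rate at most $a_\ell/2$ on its main machine and at
most $\epsilon_\ell$ on its side machine. So the total rates are at most $(1-a_\ell)+2\epsilon_\ell+a_\ell/2\le1$ and
$(1-\epsilon_\ell)+\epsilon_\ell=1$. All nodes of layer $d$ are active, and hence only $|X|$ jobs are unfinished.

\paragraph{From a schedule to a seed.}
Given a schedule, let $X$ contain each node that owns a late job, and each node $v$ for which some node in $B(v)$
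owns at least $K$ late jobs. Then $|X|$ is at most twice the number of late jobs. We show by induction on $\ell$
that the following holds during $[0,1]$ for each inactive node $v$ in layer $\ell$:
\begin{enumerate}
\item[(a)] its main machine spends time at most $\epsilon_\ell^2$ on jobs other than the main job of $v$,
\item[(b)] its side machine spends time at most $2\epsilon_\ell^2$ on jobs other than the small jobs of $v$.
\end{enumerate}
First note that (a) implies (b). No small job of $v$ is late, so they receive total time at least
$1-\theta/\epsilon_\ell\ge1-\epsilon_\ell^2$. By (a), at most $\epsilon_\ell^2$ of this is spent on the main machine.

For $\ell=0$, (a) holds since the main job is not late. Let $\ell\ge1$ and write $e:=\epsilon_{\ell-1}$, so that
$\theta\le e^3$. Let $t_v$, $t_A$, and $t_B$ be the times that the main job of $v$ spends on its own machine, on the
machines of $A(v)$, and on those of $B(v)$. It is not late and it uses one machine at a time. Thus
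$t_v+(1-\zeta_\ell)t_A+2t_B\ge1-2\theta$ and $t_v+t_A+t_B\le1$, which gives
\begin{equation}\label{eq:and}
\zeta_\ell t_A\le t_B+2\theta\qquad\text{and}\qquad1-t_v\le t_A+2t_B+2\theta.
\end{equation}
Since $v$ is inactive, one of two cases applies.
\begin{itemize}
\item No node in $B(v)$ is active. Then $t_B\le2Ke^2$ by (b), and the first inequality in~\eqref{eq:and} gives
$t_A\le3Ke^2/\zeta_\ell\le3K^2e$.
\item No node in $A(v)$ is active. Then $t_A\le Ke^2$ by (a). As $v\notin X$, each node in $B(v)$ has at least
$1/e-K$ small jobs that are neither late nor movable. They leave time at most $Ke+\theta/e\le2Ke$ on its side
machine. Hence $t_B\le2K^2e$.
\end{itemize}
In both cases the second inequality in~\eqref{eq:and} gives $1-t_v\le10K^2e=10K^2\epsilon_\ell^3\le\epsilon_\ell^2$,
which proves (a).

If a node of layer $d$ were inactive, then by (a) its demand job would still need time
$\epsilon_d-\epsilon_d^2\ge\theta$. It would be late and the node would be in $X$, a contradiction. So $X$ is a seed,
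and Lemma~\ref{lem:gadget} follows.

\subsection{Construction of hard networks}\label{sec:network}

It remains to prove Lemma~\ref{lem:network}. Throughout, $f$ is large in terms of $d$, and $\eta$ is small in terms
of $d$ and $f$. We can assume that $|V|$ is large and that $\delta|V|$ is an integer. We can also assume that
$\delta\le2\eta$. Indeed, a random set of measure $\delta$ has expected expansion at most $1-\delta/2$, so otherwise
the \textsc{No} case never occurs. We define
\[
\gamma:=f^{-d},\qquad\Gamma:=\ln(1/\gamma),\qquad t_0:=\lceil2\gamma\Gamma/\delta\rceil,\qquad t_\ell:=f^\ell t_0,
\qquad k_0:=\lceil2f\Gamma\rceil.
\]
Then $2\gamma\Gamma\le t_0\delta\le3\gamma\Gamma$, and hence $\gamma\le t_\ell\delta\le3\Gamma$ for all $\ell\le d$.

Layer $\ell$ has $N_\ell:=30^\ell|V|^{t_d}$ nodes. Each of them has a \emph{type} in $V^{t_\ell}$, and all types
occur equally often. Consider a node $v$ in a layer $\ell\ge1$. We split its type into $f$ blocks
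$y^1,\dots,y^f\in V^{t_{\ell-1}}$. A \emph{sample} for block $b$ is a node of layer $\ell-1$ that is obtained as follows.
\begin{enumerate}
\item Independently for each coordinate of $y^b$, replace the vertex by a random neighbor with probability $1/f$,
and by a uniformly random vertex otherwise.
\item Permute the coordinates uniformly at random.
\item Choose a uniformly random node of the resulting type.
\end{enumerate}
For each of the two sets $A(v)$ and $B(v)$ we draw $k_0$ samples per block, all independently. So $v$ draws
$k:=2fk_0=O_d(f^2\log f)$ samples. Finally, we call a node \emph{overloaded} if it was drawn more than $K:=f^{d+5}$
times, and we remove the overloaded nodes from all sets. Since $k\le K$, the result is a $(d,K)$-network. It has
polynomial size because $t_d$ is a constant.

\subsubsection{The \textsc{Yes} case}

Let $S$ have measure $\delta$ and expansion at most $\eta$. Put $S_0:=S$, and let $S_\ell$ be the set of vertices in
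$S$ that have at least half of their neighbors in $S_{\ell-1}$. Counting edges gives
$\mu(S\setminus S_\ell)\le2(\eta\delta+\mu(S\setminus S_{\ell-1}))$. Hence $\mu(S_d)\ge\delta/2$ for small $\eta$. We
call a node of layer $\ell$ \emph{planted} if its type has a coordinate in $S_\ell$. Let $X$ consist of
\begin{enumerate}
\item the planted nodes of layer $0$,
\item the planted nodes $v$ of the other layers that drew no planted node for $A(v)$, or none for $B(v)$,
\item the nodes that drew an overloaded node,
\item the nodes of layer $d$ that are not planted.
\end{enumerate}
By induction over the layers all planted nodes are active, so $X$ is a seed. We bound the expected fraction of
nodes of each kind. For the first kind it is at most $t_0\delta\le3\gamma\Gamma$. A planted node has a block for
which each sample is planted with probability at least $1/(2f)$. So for the second kind the fraction is at most
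$2e^{-k_0/(2f)}\le2\gamma$.

Since $G$ is regular, all nodes of a layer $\ell<d$ are drawn equally often in expectation, namely $30k$ times.
The samples are independent. So by Markov's inequality, a fixed sample is overloaded with probability at most
$30k/K$. For the third kind this gives at most $30k^2/K\le\gamma$. For the fourth kind we get at most
$e^{-t_d\delta/2}\le\gamma$. Altogether $\E|X|\le7\gamma\Gamma M$. For large $f$, Markov's inequality shows that
$|X|\le f\gamma M=M/f^{d-1}$ with probability at least $0.9$.

\subsubsection{The \textsc{No} case}

We write $G$ also for the random walk operator of the graph. Norms and inner products refer to uniform measures.

\begin{lem}\label{lem:smallset}
If $J\ge1$ and $\mu(U)\le J\delta$, then $\|G\one_U\|^2\le17J^2\eta^{1/3}\delta$.
\end{lem}
\begin{proof}
Each set $S$ with $\mu(S)\le\delta$ lies in a set of measure $\delta$, and so
$\langle\one_S,G\one_S\rangle\le\eta\delta$. Let $\lambda:=\eta^{1/3}$ and $U':=\{v:(G\one_U)(v)>\lambda\}$. Then
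$\mu(U')\le J\delta/\lambda$. We split each of $U$ and $U'$ into at most $4J/\lambda$ parts of measure at most
$\delta/2$. Applying the bound above to the unions of two parts gives
$\langle\one_{U'},G\one_U\rangle\le16J^2\eta\delta/\lambda^2$. The claim follows since
$\|G\one_U\|^2\le\lambda\mu(U)+\langle\one_{U'},G\one_U\rangle$.
\end{proof}

Let $c:=f^{-6}$. The next lemma says that a set of density $c$ cannot attract the samples of many blocks. For a
function $F$ on $V^t$, let $(TF)(y)$ be the expected value of $F$ after applying the first step of the sampling
procedure to $y$.

\begin{lem}\label{lem:smooth}
Let $t\in\{t_0,\dots,t_d\}$. Let $F:V^t\to[0,1]$ be invariant under permutations of the coordinates and satisfy
$\E F\le c$. Then $\|TF\|^2\le2c/f^4$.
\end{lem}
\begin{proof}
We use the orthogonal (Efron--Stein) decomposition $F=\sum_{I\subseteq[t]}F_I$, in which $F_I$ depends only on the
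coordinates in $I$ and has mean zero in each of them (see~\cite[Chapter~8]{OD14}). By symmetry,
$F_{\{i\}}(x)=g(x_i)$ for a single function $g:V\to[-1,1]$ with $\E g=0$. We have $t\|g\|^2\le\|F\|^2\le c$. The
operator $T$ maps $F_I$ to $f^{-|I|}G^{\otimes I}F_I$, and these functions are again orthogonal. As $G$ is a
contraction,
\begin{equation}\label{eq:levels}
\|TF\|^2\le c^2+f^{-2}\,t\|Gg\|^2+f^{-4}c.
\end{equation}
Let $U:=\{v:|g(v)|>c\}$ and split $g$ into $g_1:=g\cdot\one_U$ and $g_2:=g-g_1$. We have
$\mu(U)\le1/(tc)\le\delta/(\gamma c)$ and $|Gg_1|\le G\one_U$. Since $t\delta\le3\Gamma$, Lemma~\ref{lem:smallset} gives
$t\|Gg_1\|^2\le c^{3/2}$ if $\eta$ is small enough.

Let $W:=t\|g_2\|^2$ and $Y(x):=\sum_i(g_2(x_i)-\E g_2)$. Then $\langle F,Y\rangle=t\langle g,g_2\rangle=W$. The terms
of $Y$ are independent, have mean zero, are at most $2c$ in absolute value, and have total variance at most $W$.
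Therefore $\E Y^4\le3W^2+4c^2W$, and H\"older's inequality yields
\[W\le\|F\|_{4/3}\|Y\|_4\le c^{3/4}(3W^2+4c^2W)^{1/4}.\]
If $W\ge4c^2$ then this implies $W\le2c^{3/2}$. If $W<4c^2$ then the same bound holds as $c\le1/4$. Hence
$t\|Gg\|^2\le2t\|Gg_1\|^2+2W\le6c^{3/2}$. Now~\eqref{eq:levels} gives
$\|TF\|^2\le c(f^{-6}+6f^{-5}+f^{-4})\le2c/f^4$.
\end{proof}

Fix $\ell\ge1$ and a set $Z$ of at most $cN_{\ell-1}$ nodes of layer $\ell-1$. Let $F(x)$ be the probability that
the last two steps of the sampling procedure turn the tuple $x$ into a node of $Z$. Then Lemma~\ref{lem:smooth}
applies to $F$. For a node $v$ with blocks $y^1,\dots,y^f$, both $A(v)$ and $B(v)$ meet $Z$ with probability at most
$(k_0\sum_b(TF)(y^b))^2$. The average of this bound over layer $\ell$ is at most
\[k_0^2\,(f\|TF\|^2+f^2c^2)\le3k_0^2\,c/f^3=O_d(c\log^2(f)/f).\]
Before the removal of the overloaded nodes, which only shrinks the sets, these events are independent for
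different nodes $v$. A sum of independent indicators with mean $\nu$ is at least $a$ with probability at most
$(e\nu/a)^a$. So for large $f$, the probability that at least $cN_\ell/2$ of the events occur is at most
$f^{-cN_\ell/4}=f^{-7.5\,cN_{\ell-1}}$. There are at most $(e/c)^{cN_{\ell-1}}\le f^{7cN_{\ell-1}}$ choices for $Z$.
Since $N_0$ is large, with probability at least $0.9$ fewer than $cN_\ell/2$ of the events occur for every $\ell$ and
every $Z$.

Assume this, and let $|X|\le M/f^7$. As $M\le2\cdot30^dN_0$, we have $|X|\le cN_0/2$ for large $f$. By induction,
layer $\ell$ has at most $cN_\ell/2+|X|\le cN_\ell$ active nodes. In particular $X$ is not a seed. This finishes the
proof of Lemma~\ref{lem:network}.

\section{Hardness for restricted assignment}\label{sec:np}

In this section we prove Theorem~\ref{thm:np}. We start from the PCP of Dinur, Fischer, Kindler, Raz, and
Safra~\cite{DFKRS11}. They consider $N$ quadratic equations, each in a constant number of variables, over a field
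$\mathbb F$ of size up to $2^{\sqrt{\log N}}$. They show that it is NP-hard to decide whether all equations or at most a
$2/|\mathbb F|$ fraction can be satisfied. A field of polylogarithmic size gives the following.

\begin{thm}[\cite{DFKRS11}]\label{thm:pcp}
There is a constant $q$ for which the following problem is NP-hard. Given $N$ constraints, each on $q$ distinct
variables over an alphabet $\Sigma$ of size $(\log N)^{O(1)}$, distinguish whether all constraints can be satisfied
or at most a $(\log N)^{-q}$ fraction.
\end{thm}

We assume that $N$ is large and that each single constraint is satisfiable. Let
\[g:=\big\lceil\sqrt{\log N\log\log N}\,\big\rceil,\qquad w:=\big\lceil\log_2|\Sigma|+\log\log N\big\rceil,\qquad L:=g+2.\]

\begin{lem}\label{lem:hypergraph}
From an instance of Theorem~\ref{thm:pcp} we can construct in polynomial time a hypergraph (with parallel edges)
on $M$ vertices, whose degrees and edge sizes are at most some integer $\Delta=2^{O(g)}$, such that
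\begin{enumerate}
\item in the first case some set of at most $(w/g)M$ vertices meets all edges,
\item in the second case each set of at most $M/(16q)$ vertices misses at least $M/2$ edges.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
For each vertex we create a machine and a job of size $1$ that can run only there. For each edge we create a job of
size $1/\Delta$ that can run on the machines of its vertices. This is an $(M,\theta)$-gadget with
$\theta:=1/(2\Delta^2)$.

In the first case we run all edge jobs on the machines of the given set, so that only their vertex jobs remain
unfinished. In the second case, given a schedule, let $X$ be the set of vertices whose job is late. The job of an
edge that misses $X$ receives time at most $\Delta\theta=1/(2\Delta)$ by time $1$, and so it is late. Thus there are
always at least $M/(16q)$ late jobs.

We apply Lemma~\ref{lem:phases} with $R:=\lfloor g/w\rfloor=\Theta(\sqrt{\log N/\log\log N})$. The number of jobs is
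$n=M\cdot2^{O(g^2/w)}=N^{O(1)}$, and the gap is $R/(144q)=\Omega(\sqrt{\log n/\log\log n})$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:hypergraph}.

\paragraph{Encoding the alphabet.}
We construct sets $W_a\subseteq[g]$ with $|W_a|\le w$, one for each $a\in\Sigma$, such that each $B\subseteq[g]$ with
$|B|\le g/2$ contains $W_a$ for at most $L$ symbols $a$. We choose them one by one and consider the potential
$\sum_B2^{n_B}$, where $B$ ranges over these subsets and $n_B$ counts the sets chosen so far that lie in $B$. If the
next set consists of $w$ independent random elements, then the potential grows in expectation by a factor of at
most $1+2^{-w}\le1+1/|\Sigma|$. We pick a choice that is at least this good, in time $(2^gg^w)^{O(1)}=N^{O(1)}$. The final
potential is at most $e\cdot2^g$, so $n_B\le L$ for each $B$.

\paragraph{Bounding the degrees.}
We replace each variable by one \emph{copy} for each of its occurrences. On the copies of a variable we fix a
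$D$-regular multigraph whose nontrivial normalized eigenvalues are at most $\lambda:=1/(8qL^{q-1}|\Sigma|)$ in absolute
value. Powers of explicit constant degree expanders provide such graphs for all numbers of vertices, with a common
degree $D$ that satisfies $qg\le D\le(\log N)^{O(1)}$ (see~\cite[Chapter~21]{AB09}). Each constraint gives rise to $D^q$
\emph{new constraints}: for each of its $q$ occurrences we choose one of the $D$ neighbors of the corresponding copy,
and we impose the constraint on the chosen copies. There are $qN$ copies, and each of them appears in $D^q$ new
constraints.

\paragraph{Definition of the hypergraph.}
The vertices are the pairs $(u,b)$ of a copy $u$ and an element $b\in[g]$, so $M=gqN\le ND^q$. A set $B$ of vertices
\emph{satisfies} a new constraint on the copies $u_1,\dots,u_q$ if the constraint has a satisfying tuple
$(a_1,\dots,a_q)$ with $\{u_i\}\times W_{a_i}\subseteq B$ for all $i$. For each new constraint, with
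$U:=\{u_1,\dots,u_q\}\times[g]$, we add the edge $U\setminus B$ for each $B\subseteq U$ that does not satisfy it. A set of
vertices meets all of these edges if and only if it satisfies the new constraint. We can take $\Delta:=D^q2^{qg}$.

If there is a satisfying assignment, we select $\{u\}\times W_a$ for each copy $u$ of a variable with value $a$. This
proves the first property.

\paragraph{Soundness.}
Consider the second case and let $|X|\le M/(16q)$. Call a copy \emph{heavy} if more than $g/2$ of its vertices are in
$X$. There are at most $N/8$ heavy copies, so at most $1/8$ of the new constraints contain one. The \emph{list} of
any other copy $u$ consists of the at most $L$ symbols $a$ with $\{u\}\times W_a\subseteq X$. Heavy copies get the empty
list.

For a variable $v$ let $p_v(a)$ be the fraction of its copies whose list contains $a$. For an occurrence $o$ of $v$ let
$p_o(a)$ be this fraction among the $D$ neighbors of its copy. These vectors have $\ell_1$-norm at most $L$. By the
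eigenvalue bound, for each $a$ the average of $|p_o(a)-p_v(a)|$ over the occurrences of $v$ is at most $\lambda$.

The fraction of new constraints that have a satisfying tuple in their lists equals the average over the original
constraints of
\[\sum_{(a_1,\dots,a_q)\text{ satisfying}}\ \prod_{i=1}^qp_{o_i}(a_i),\]
where $o_1,\dots,o_q$ are the occurrences in the constraint. We replace the vectors $p_{o_i}$ one at a time by the
vectors of their variables. This changes the average by at most $qL^{q-1}\lambda|\Sigma|=1/8$. To bound the new
average, assign values to the variables independently such that $v$ gets value $a$ with probability at least
$p_v(a)/L$. The expected fraction of satisfied constraints is at least $L^{-q}$ times the new average. Hence the
latter is at most $L^q(\log N)^{-q}\le1/8$.

It follows that $X$ satisfies at most $3/8$ of the new constraints. It misses an edge for each of the others, and so
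it misses at least $ND^q/2\ge M/2$ edges. This finishes the proof of Lemma~\ref{lem:hypergraph}.

\begin{thebibliography}{DFK{\etalchar{+}}11}
\providecommand{\etalchar}[1]{$^{#1}$}
\small

\bibitem[AALR99]{AALR99}
B.~Awerbuch, Y.~Azar, S.~Leonardi, and O.~Regev.
Minimizing the flow time without migration. In \emph{STOC}, 1999.

\bibitem[AB09]{AB09}
S.~Arora and B.~Barak.
\emph{Computational Complexity: A Modern Approach}. Cambridge University Press, 2009.

\bibitem[Ade26]{Ade26}
I.~Aden-Ali.
Optimal online discrepancy minimization in linear time. arXiv:2607.04388, 2026.

\bibitem[ARW23]{ARW23}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
A PTAS for minimizing weighted flow time on a single machine. In \emph{STOC}, 2023.

\bibitem[AT26]{AT26}
D.~J. Altschuler and K.~Tikhomirov.
Online Beck--Fiala down to logarithmic sparsity. arXiv:2607.14238, 2026.

\bibitem[BGK18]{BGK18}
J.~Batra, N.~Garg, and A.~Kumar.
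Constant factor approximation algorithm for weighted flow time on a single machine in pseudo-polynomial time.
In \emph{FOCS}, 2018.

\bibitem[BK15]{BK15}
N.~Bansal and J.~Kulkarni.
Minimizing flow-time on unrelated machines. In \emph{STOC}, 2015.

\bibitem[BRS22]{BRS22}
N.~Bansal, L.~Rohwedder, and O.~Svensson.
Flow time scheduling and prefix Beck--Fiala. In \emph{STOC}, 2022.

\bibitem[DFKRS11]{DFKRS11}
I.~Dinur, E.~Fischer, G.~Kindler, R.~Raz, and S.~Safra.
PCP characterizations of NP: toward a polynomially-small error-probability.
\emph{Computational Complexity}, 20, 2011.

\bibitem[FKL19]{FKL19}
U.~Feige, J.~Kulkarni, and S.~Li.
A polynomial time constant approximation for minimizing total weighted flow-time. In \emph{SODA}, 2019.

\bibitem[GK06]{GK06}
N.~Garg and A.~Kumar.
Better algorithms for minimizing average flow-time on related machines. In \emph{ICALP}, 2006.

\bibitem[GK07]{GK07}
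N.~Garg and A.~Kumar.
Minimizing average flow-time: upper and lower bounds. In \emph{FOCS}, 2007.

\bibitem[GKM08]{GKM08}
N.~Garg, A.~Kumar, and V.~N. Muralidhara.
Minimizing total flow-time: the unrelated case. In \emph{ISAAC}, 2008.

\bibitem[KK26]{KK26}
G.~Karakostas and S.~G. Kolliopoulos.
The benefit of migration in throughput maximization on unrelated machines and under restricted assignment.
arXiv:2611.27918, 2026.

\bibitem[LL78]{LL78}
E.~L. Lawler and J.~Labetoulle.
On preemptive scheduling of unrelated parallel processors by linear programming.
\emph{Journal of the ACM}, 25, 1978.

\bibitem[LR07]{LR07}
S.~Leonardi and D.~Raz.
Approximating total flow time on parallel machines.
\emph{Journal of Computer and System Sciences}, 73, 2007.

\bibitem[LSV86]{LSV86}
L.~Lov\'asz, J.~Spencer, and K.~Vesztergombi.
Discrepancy of set-systems and matrices. \emph{European Journal of Combinatorics}, 7, 1986.

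\bibitem[LY94]{LY94}
C.~Lund and M.~Yannakakis.
On the hardness of approximating minimization problems. \emph{Journal of the ACM}, 41, 1994.

\bibitem[MZ26]{MZ26}
N.~Megow and B.~Zondervan.
The power of migration on identical machines is two. arXiv:2611.12034, 2026.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PY91]{PY91}
C.~H. Papadimitriou and M.~Yannakakis.
Optimization, approximation, and complexity classes.
\emph{Journal of Computer and System Sciences}, 43, 1991.

\bibitem[RS10]{RS10}
P.~Raghavendra and D.~Steurer.
Graph expansion and the unique games conjecture. In \emph{STOC}, 2010.

\bibitem[RST12]{RST12}
P.~Raghavendra, D.~Steurer, and M.~Tulsiani.
Reductions between expansion problems. In \emph{CCC}, 2012.

\bibitem[RW21]{RW21}
L.~Rohwedder and A.~Wiese.
A $(2+\epsilon)$-approximation algorithm for preemptive weighted flow time on a single machine.
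In \emph{STOC}, 2021.

\bibitem[Sit17]{Sit17}
R.~Sitters.
Approximability of average completion time scheduling on unrelated machines.
\emph{Mathematical Programming}, 161, 2017.

\bibitem[SV26]{SV26}
G.~Smirnov and R.~Vershynin.
Discrepancy and Fisher information. arXiv:2605.13107, 2026.

\bibitem[SW99]{SW99}
P.~Schuurman and G.~J. Woeginger.
Polynomial time approximation algorithms for machine scheduling: ten open problems.
\emph{Journal of Scheduling}, 2, 1999.

\end{thebibliography}

\appendix

\section{Omitted proofs}

\subsection{Preprocessing the instance}\label{app:simplify}

Let $q_j:=\min_ip_{ij}$ and $S:=\sum_jq_j$. Clearly $\OPT\ge S$. If we run the jobs one at a time in the order of
their release, each on its fastest machine, then each flow time is at most $S$. Hence $\OPT\le nS$.

We replace each $p_{ij}>n^3S$ by $\infty$ and each $p_{ij}<S/n^2$ by $S/n^2$. This does not increase $P$, and afterwards
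$P\le n^5$. Any schedule for the new instance is valid for the old one. Conversely, take an optimal schedule for the
old instance. At the completion time of each job $j$ we insert an interval of length $S/n^2$ in which only $j$ runs,
on its fastest machine. If $q_j\le S/n^2$, then this interval alone completes $j$. Otherwise none of its processing
times was raised to $S/n^2$, and at most a fraction $nS/(n^3S)=1/n^2$ of it was processed on machines that are now
forbidden. The inserted interval suffices for this fraction. Each completion time grows by at most $S/n$, so the
optimum at most doubles.

Finally, we scale time such that the smallest processing time is $1$, and we round the release times up to
integers. Delaying a schedule by one unit makes it valid for the rounded release times. Also, the flow times with
respect to the old and the new release times differ by at most $1$ per job. Each of these two effects changes the
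objective by at most $n\le\OPT$.

\end{document}
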